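\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\bv}{\mathbf v}
\newcommand{\form}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
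\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Quantized quiver varieties and canonical bases]{Quantized quiver varieties and canonical bases: dimensions of simple modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the dimensions of all finite dimensional simple modules of the quantum Hamiltonian reduction attached to a quiver without loops, for every dimension vector and every complex parameter $\lambda$. The modules are labelled by elements of the canonical base of the quantum group of the $\lambda$-integral root system, and the dimension is an explicit residue evaluated on the label. A dimension preserving transfer to integral parameters of another quiver follows. The result covers the spherical symplectic reflection algebras of all wreath product groups.
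\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantized quiver varieties}
Let $\mathcal Q$ be a quiver without loops, with vertex set $I$. Let $E$ be the space of its representations of dimension $v$, let $G$ be the group of base changes, and let $D$ be the ring of differential operators on $E$. Quantum Hamiltonian reduction at $\lambda\in\C^I$ gives the algebra
\[
\A_\lambda(v)=\bigl(D/D\{\xi_E-\lambda(\xi)\mid\xi\in\g\}\bigr)^G .
\]
Framings are included by adding a vertex of dimension one. When the moment map is flat, this algebra quantizes an affine Nakajima quiver variety. Among the examples are the spherical subalgebras of the symplectic reflection algebras for $\mathfrak S_n\ltimes\Gamma^n$, where $\Gamma\subset\mathrm{SL}_2(\C)$ is finite \cite{EGGO}.

Bezrukavnikov and Losev \cite{BL}, and then Losev \cite{Lo1}, counted the finite dimensional simple modules for quivers of finite and affine type, at parameters of finite homological dimension. Their answer involves the real roots $\beta$ with $\lambda\cdot\beta\in\Z$. We study the next question:
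\begin{quote}
What are the finite dimensional simple $\A_\lambda(v)$-modules, and what are their dimensions?
\end{quote}

There are partial answers. For integral $\lambda$ the modules are related to Lusztig's perverse sheaves \cite{We}. That these give all the modules amounts to a microlocal characterization of the sheaves, for which see \cite{We,He,Sing}; we claim no novelty for that characterization. For cyclic $\Gamma$ one can use the characters of category $\mathcal O$ \cite{RSVV,Lo2}. For other $\Gamma$ this category is not available. There the case $n=1$ is treated in \cite{CBH}, and special families of modules are constructed in \cite{EM,Gan}. We know of no earlier general dimension formula at nonintegral parameters, even for these algebras.

\subsection{Fourier transforms and characters}
In \cite{Na}, Nakajima computes characters of modules over quantum loop algebras from sheaves on a space of quiver representations. He applies the Fourier transform, which exchanges the skyscraper sheaf and the constant sheaf, and keeps only the sheaves whose support is then the whole space. Reflection functors identify the general fibre. When there is an open orbit, connectedness of the stabilizer leaves a single sheaf.

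We too use Fourier transforms and reflection functors, for twisted equivariant $D$-modules (\S\ref{sec:refl}). The condition of full support resembles a Fourier invariant one, semistability of the characteristic variety. The analogy is as follows.
\begin{center}
\begin{tabular}{c|c}
in \cite{Na} & in this paper\\ \hline
full support after Fourier transform & $\theta$-semistability\\
skyscraper and constant sheaves & stabilities $\theta$ and $-\theta$\\
open orbit, connected stabilizer & reflection to $\mathrm{pt}/\GL_n$\\
truncated $q$-character & multiplicities of $G$-types
\end{tabular}
\end{center}

\subsection{Dimensions via the canonical base}
Let $\Pi_\lambda$ be the base of the system of real roots $\beta$ with $\lambda\cdot\beta\in\Z$. Let $\mathbf B_\lambda$ be the canonical base of the quantum group with generators $e_\beta$, $\beta\in\Pi_\lambda$. The first key observation is that Fourier transforms and reflection functors reduce the whole twisted category in dimension $\beta\in\Pi_\lambda$ to a point. It thus has a single simple object $C_\beta$, and the $C_\beta$ multiply like the $e_\beta$.

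Our main result (Theorem~\ref{thm:main}) says the following. Define a functional $\Phi$ on the degree $v$ part of the quantum group, specialized at $q=-1$, by
\[
\Phi(e_{\beta_1}\cdots e_{\beta_n})=\operatorname{Res}\ \prod_a z_a^{\lambda\cdot\beta_a-\langle\beta_a,v\rangle}\prod_{a<b}(z_b-z_a)^{(\beta_a,\beta_b)} .
\]
Here $\langle\ ,\ \rangle$ is the Euler form and $(\ ,\ )$ is its symmetrization. Then the finite dimensional simple $\A_\lambda(v)$-modules correspond to the $b\in\mathbf B_\lambda$ of degree $v$ with $\Phi(b)\ne0$, and the dimension is $\Phi(b)$. There is no condition on the type of $\mathcal Q$, on $v$ or on $\lambda$.

The formula sees only the integral roots. Hence all dimensions can be transferred to integral parameters of another quiver (Corollary~\ref{cor:transfer}). This is analogous to endoscopy for Hecke categories \cite{LY}.

\subsection{A second observation}
It remains to show that no module is missed. We prove that when $(v,v)\le0$ a simple object cannot be semistable for both $\theta$ and $-\theta$, where $\theta$ is generic. This was suggested by the long wall-crossing functor of \cite{BL}. We then bound the number of unstable objects by adapting Vogan's method of lowest $K$-types \cite{Vo} to the Harder--Narasimhan strata. These strata were used for $D$-modules by McGerty and Nevins \cite{MN}.

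\subsection{What is left to do}
Three topics are not treated.
\begin{itemize}
\item Quivers with loops are excluded.
\item For a symplectic reflection algebra we obtain the modules of the spherical subalgebra. We do not compute the other isotypic components for the finite group.
\item If the moment map is not flat, our algebra, denoted $\A^0_\lambda(v)$ in \cite{BL}, can differ from the global sections of the quantized resolution. We consider only the former.
\end{itemize}

The paper is arranged as follows. \S\S\ref{sec:D},~\ref{sec:roots} are preliminaries. In \S\ref{sec:refl} we construct the modules $C_\beta$. In \S\ref{sec:char} we attach a simple $D$-module to each canonical base element and compute its character. In \S\ref{sec:all} we show that the list is complete, and in \S\ref{sec:fd} we deduce the main result.

\section{Preliminaries (I) -- Twisted $D$-modules}\label{sec:D}

\subsection{Definition}
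Let $\mathcal Q=(I,\Omega)$ be a finite quiver without loops. Put $u\cdot v=\sum u_iv_i$, $|v|=\sum v_i$, and
\[
\langle u,v\rangle=u\cdot v-\sum_{(i\to j)\in\Omega}u_iv_j,\qquad (u,v)=\langle u,v\rangle+\langle v,u\rangle .
\]
For an $I$-graded space $V$ of dimension $v$ let
\[
E_v=\bigoplus_{i\to j}\Hom(V_i,V_j),\qquad G_v=\prod_i\GL(V_i),\qquad T_v=T^*E_v .
\]
We omit $v$ when it is fixed. Points of $T$ are representations of the double quiver. We filter $D=D(E)$ by order and put $S=\gr D=\C[T]$. For $\xi\in\g$ let $\xi_E$ be the vector field by which $\xi$ acts on $\C[E]$, and put $\lambda(\xi)=\sum\lambda_i\tr\xi_i$. For a rational $G$-module $X$ write $X[U]=\Hom_G(U,X)$.

A \emph{$\lambda$-module} is a finitely generated $D$-module $P$ with a compatible rational $G$-action whose differential is $\xi_E-\lambda(\xi)$. The scalars $\C^*\subset G$ act on it with weight $-\lambda\cdot v$. Tensoring with a character of $G$ changes $\lambda$ by an element of $\Z^I$. For a $G$-stable good filtration we have $\gr P\cong P$ as $G$-modules. The characteristic variety $\Ch P$ consists of modules over the preprojective algebra.

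We call $P$ \emph{admissible} if $P[U]$ is finite dimensional for every irreducible $U$. Since $(\gr P)[U]$ is finitely generated over $S^G$, this means that $\Ch P$ consists of nilpotent modules. These form a Lagrangian variety \cite[\S12]{Lu1}, so admissible modules are holonomic and have finite length. We use the same terms for a product $\prod G_{v^j}$ acting on $\prod E_{v^j}$.

Reversing some arrows does not change the Weyl algebra $D$. It changes $\xi_E$ by the differential of a character which is trivial on scalars. Tensoring with that character gives the \emph{Fourier transform}, an equivalence between $\lambda$-modules for the two orientations. It preserves holonomicity.

\begin{Lemma}\label{lem:basic}
Put $\U=D\rtimes U(\g)$.

\textup{(1)} If $P$ is simple, $W$ is irreducible and $P[W]\neq0$, then $P[W]$ is a simple $\U^G$-module, and it determines $P$.

\textup{(2)} The functor $P\mapsto P^G$ gives a bijection from simple admissible $\lambda$-modules with $P^G\ne0$ to finite dimensional simple $\A_\lambda(v)$-modules.

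\textup{(3)} A simple admissible module for a product is an external product of simple admissible modules.
\end{Lemma}

\begin{proof}
If $Y$ is a finitely generated projective object, $\Hom(Y,-)$ matches the simple quotients of $Y$ with the simple modules over its endomorphism ring.

(1) Take $Y=D\otimes W$, which represents $P\mapsto P[W]$ on $D$-modules with a compatible $G$-action. Its endomorphism ring is $(D\otimes\operatorname{End}W)^G$, a quotient of $\U^G$.

(2) Take $Y=D/D\{\xi_E-\lambda(\xi)\}$, which represents $P\mapsto P^G$ on $\lambda$-modules. A simple $P$ with $P^G\ne0$ is a quotient of $Y\otimes_{\A_\lambda(v)}P^G$. Each $Y[U]$ is finitely generated over $\A_\lambda(v)$. So $P$ is admissible if $\dim P^G<\infty$.

(3) Let $N$ be such a module for two factors. An isotypic component for the second group has finite multiplicities for the first. It therefore contains a simple admissible module $N_1$ for the first factor. As $\operatorname{End}N_1=\C$, the map $N_1\boxtimes\Hom(N_1,N)\to N$ is injective, hence bijective.
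\end{proof}

\subsection{Stability}
Let $\theta\in\Q^I$. The \emph{slope} of $u\neq0$ is $\theta\cdot u/|u|$. A point of $T$ is $\theta$-semistable if it has no subrepresentation of larger slope. We call a $\lambda$-module $P$ \emph{$\theta$-semistable} if $\Ch P$ contains such a point, and \emph{$\theta$-unstable} otherwise.

Adding a constant vector to $\theta$ and rescaling, we may assume $\theta\in\Z^I$ and $\theta\cdot v=0$. Put $\chi=\prod\det_i^{\theta_i}$. By \cite{Ki}, a point is semistable if and only if some $f\in S[\chi^n]$ with $n>0$ does not vanish at it.

\begin{Lemma}\label{lem:ss}
$P$ is $\theta$-semistable if and only if, for some irreducible $U$, we have $P[U\chi^n]\neq0$ for infinitely many $n>0$. In particular, semistability is preserved by Fourier transforms and by tensoring with characters.
\end{Lemma}

\begin{proof}
Suppose that a semi-invariant $f$ as above does not vanish on $\Ch P$. Then some irreducible $U\subset\gr P$ is killed by no power of $f$. Conversely, suppose that all such $f$ vanish on $\Ch P$. The module $\bigoplus_{n\ge0}(\gr P)[U\chi^n]$ is finitely generated over $\bigoplus_{n\geq0}S[\chi^n]$ and is killed by a power of the irrelevant ideal. So it is zero in large degrees.
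\end{proof}

\subsection{Induction and the Grothendieck ring}\label{subsec:ind}
The $\lambda$-modules are the coherent modules on the stack $\M_v=[E_v/G_v]$ over differential operators twisted by the $\lambda_i$-th powers of the line bundles $\det V_i$ (see \cite{BB,MN}). Let $\mathcal D_\lambda(v)$ be the bounded derived category with holonomic cohomology. We use the usual functors and base change on these categories. The Fourier transform extends to a $t$-exact equivalence.

Let $\bv=(v^1,\dots,v^r)$ be a sequence with sum $v$. Choose $V=\bigoplus V^j$ with $\dim V^j=v^j$. Let $\nu$ be the one-parameter subgroup acting on $V^j$ by $z^{-j}$. The subscripts $0$, $>0$, $\geq0$, $<0$, $\le0$ refer to $\nu$-weights. Thus $G_0=\prod G_{v^j}$, and $G_{\ge0}$, $E_{\ge0}$, $T_{\ge0}$ consist of the elements preserving the flag $V^1\subset V^1\oplus V^2\subset\cdots$. Put $\fu=\g_{>0}$. Consider
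\[
\prod_j\M_{v^j}\xleftarrow{\ \mathsf r\ }\mathcal F_{\bv}=[E_{\ge0}/G_{\ge0}]\xrightarrow{\ \mathsf p\ }\M_v .
\]
The map $\mathsf p$ is projective. The map $\mathsf r$ is smooth of relative dimension $d(\bv)=-\sum_{a<b}\langle v^b,v^a\rangle$, and its fibres are quotients of affine spaces by unipotent groups. Determinants are multiplicative in exact sequences, so the two twists agree on $\mathcal F_\bv$. As in \cite{Lu1} we obtain an associative operation
\[
\Ind=\mathsf p_*\mathsf r^![-d(\bv)].
\]
Its right adjoint is $\mathsf r_*\mathsf p^!$, up to a shift. The standard estimate for a proper direct image gives the following (cf.\ \cite[\S13]{Lu1}):
\begin{equation}\label{eq:est}
\parbox{0.82\textwidth}{Every point of $\Ch(\Ind N)$ has a flag of subrepresentations of type $\bv$ whose associated graded lies in $\Ch N$.}
\end{equation}
In particular, $\Ind$ preserves admissibility.

We use Mochizuki's theorem \cite{Mo}: for a projective direct image of a semisimple holonomic module, the cohomology modules $H^k$ are semisimple and the hard Lefschetz maps $H^{-k}\to H^k$ are isomorphisms. The Lefschetz operator for $\mathsf p$ is equivariant. So the induction of a simple module is the direct sum of its shifted cohomology modules in $\mathcal D_\lambda(v)$.

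Let $\K=\bigoplus_v\K_v$ be the free $\Z[q^{\pm1}]$-module on the simple admissible $\lambda$-modules. A semisimple complex has the class $\sum q^k[H^k]$. Induction makes $\K$ an algebra. The \emph{bar involution} fixes simple modules and inverts $q$. It is multiplicative by hard Lefschetz. Define a bilinear form by
\[
\form{L}{L'}=\sum_kq^k\dim\Ext^k_{\mathcal D_\lambda(v)}(L,L')\ \in\ \delta_{L,L'}+q\Z[[q]]
\]
for simple $L$, $L'$. The same sum computes $\form{A}{B}$ for semisimple complexes $A$, $B$, provided the class of $A$ is bar invariant.

\section{Preliminaries (II) -- Integral roots and the canonical base}\label{sec:roots}

\subsection{Integral roots}
Let $\alpha_i$ be the coordinate vectors, and put $s_iu=u-(u,\alpha_i)\alpha_i$. Define $s_i\lambda$ by $s_i\lambda\cdot u=\lambda\cdot s_iu$, and similarly $s_i\theta$. Let $\Delta_\lambda$ be the set of real roots $\beta$ with $\lambda\cdot\beta\in\Z$.

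It has a base $\Pi_\lambda\subset\Delta_\lambda^+$ \cite[\S2]{KT}. This means that $(\beta,\gamma)\le0$ for distinct $\beta,\gamma\in\Pi_\lambda$, and that $\Delta_\lambda^+$ is the image in $\Z^I$ of the set of positive real roots for the Cartan matrix $((\beta,\gamma))$. The base consists of the elements of $\Delta_\lambda^+$ that are not sums of two or more such elements. It may be infinite or linearly dependent.

If $\lambda_i\in\Z$, then $\alpha_i\in\Pi_\lambda$. If $\lambda_i\notin\Z$, then $s_i$ maps $\Delta_\lambda^+$ onto $\Delta^+_{s_i\lambda}$, so $s_i\Pi_\lambda=\Pi_{s_i\lambda}$.

\subsection{The quantum group}
For words $\bb=(\beta_1,\dots,\beta_n)$ and $\bg$ in $\Pi_\lambda$, write $e_{\bb}=e_{\beta_1}\cdots e_{\beta_n}$ and put
\begin{equation}\label{eq:form}
\form{e_{\bb}}{e_{\bg}}=(1-q^2)^{-n}\sum_{w}q^{-\sum_{a<b,\ w(a)>w(b)}(\beta_a,\beta_b)} .
\end{equation}
The sum is over the bijections $w$ with $\gamma_{w(a)}=\beta_a$. Let $\mathbf f$ be the quotient of the free $\Q(q)$-algebra on the $e_\beta$ by the radical of this form. Grade it by $\deg e_\beta=\beta\in\Z^I$. Each $\mathbf f_v$ involves only finitely many generators.

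We use the following facts from \cite[Chapters 1, 14, 33]{Lu2}, where our $q$ is written $v^{-1}$.
\begin{itemize}
\item $\form{e_\beta^n}{e_\beta^n}=([n]!)^2\prod_{k=1}^n(1-q^{2k})^{-1}$.
\item The $\Z[q^{\pm1}]$-algebra generated by the $e_\beta^n/[n]!$ has the canonical base $\mathbf B_\lambda=\bigsqcup_v\mathbf B_{\lambda,v}$. Its elements are bar invariant and satisfy $\form bb\in1+q\Z[[q]]$.
\item Each $e_{\bb}$ is a $\Z_{\geq0}[q^{\pm1}]$-linear combination of $\mathbf B_\lambda$.
\item At $q=1$ we obtain $U(\mathfrak n_\lambda)$, where $\mathfrak n_\lambda$ is the positive part of the Kac--Moody algebra with Cartan matrix $((\beta,\gamma))$.
\end{itemize}

Put $a_v=\dim\mathbf f_v$. Let $a_v^\theta$ be the dimension in degree $v$ of the enveloping algebra of the part of $\mathfrak n_\lambda$ having the same slope as $v$. An \emph{unstable type} is a sequence $\bv$ with $r\ge2$ and strictly decreasing slopes. Let $J_v^\theta$ be the span of the $\mathbf f_u\mathbf f_{v-u}$ for which $u$ has larger slope than $v$.

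\begin{Lemma}\label{lem:pbw}
We have $\dim J^\theta_v\geq a_v-a_v^\theta=\sum_{\bv}\prod_ja^\theta_{v^j}$, where $\bv$ runs over the unstable types with sum $v$.
\end{Lemma}

\begin{proof}
Order a homogeneous base of $\mathfrak n_\lambda$ by decreasing slope and apply the Poincar\'e--Birkhoff--Witt theorem. This gives the equality. It also shows that at $q=1$ the products defining $J_v^\theta$ span at least $a_v-a^\theta_v$ dimensions. Rank cannot increase under specialization.
\end{proof}

\section{Reflection functors and the modules $C_\beta$}\label{sec:refl}

\subsection{Reflection}
Fix a vertex $i$, and make it a source by a Fourier transform. Put $\widetilde V=\bigoplus_{i\to j}V_j$. Let $\M_v^\circ\subset\M_v$ be the open part where $V_i\to\widetilde V$ is injective. It is empty if $s_iv$ has a negative entry. Otherwise reverse the arrows at $i$, and let $\M^\circ_{s_iv}$ be the part where $\widetilde V\to V_i'$ is surjective. Taking the cokernel gives an isomorphism $\M_v^\circ\cong\M^\circ_{s_iv}$, with an exact sequence of bundles
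\begin{equation}\label{eq:seq}
0\to V_i\to\widetilde V\to V_i'\to0 .
\end{equation}
Taking determinants identifies the twist $\lambda$ with the twist $s_i\lambda$. Compare the quantum reflection isomorphisms of \cite{BL}.

\begin{Proposition}\label{prop:C}
Let $\beta\in\Pi_\lambda$ and $n\geq1$.

\textup{(1)} There is a unique simple holonomic $\lambda$-module $C_\beta^{(n)}$ in dimension $n\beta$. Its $\Ext$-algebra is $H^*(B\GL_n)$.

\textup{(2)} Put $C_\beta=C_\beta^{(1)}$ and let $U$ be irreducible. Then $\dim C_\beta[U]=\dim U$ if the scalars act on $U$ with weight $-\lambda\cdot\beta$, and $C_\beta[U]=0$ otherwise. In particular, $C_\beta$ is admissible.

\textup{(3)} We have $\mathsf r_*\mathsf p^!C_\beta=0$ for every sequence $\bv$ with sum $\beta$ and at least two nonzero terms.
\end{Proposition}

\begin{proof}
We prove (1) and (2) by induction on $|\beta|$. If $\beta=\alpha_i$, then $\M_{n\beta}=B\GL_n$ and the twist is integral, so both are clear. Otherwise choose $i$ with $(\beta,\alpha_i)>0$. Then $\alpha_i\notin\Pi_\lambda$. Hence $\lambda_i\notin\Z$, and $s_i\beta\in\Pi_{s_i\lambda}$ is smaller than $\beta$.

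A point outside $\M^\circ_{n\beta}$ has the simple representation at $i$ as a direct summand. The twist is nonintegral on the group $\C^*$ scaling this summand. So the fibre of any twisted complex at this point vanishes. Therefore restriction to $\M^\circ_{n\beta}$ is an equivalence of derived categories, with inverse the direct image. The same holds on the reflected side. We obtain a $t$-exact equivalence $\mathcal D_\lambda(n\beta)\simeq\mathcal D_{s_i\lambda}(ns_i\beta)$, which proves (1).

Fourier transforms do not affect (2). By the previous paragraph, $C_\beta[U]$ is the total cohomology of the quasi-coherent sheaf $C_\beta\otimes U^*$ on $\M_\beta^\circ$. The same is true on the reflected side. Now $U^*$ is a tensor product of Schur functors of the $V_j$ and powers of their determinants. Using \eqref{eq:seq}, replace $V_i$ by the complex $\widetilde V\to V_i'$. This resolves the bundle $U^*$ by a bounded complex of bundles attached to representations of $G_{s_i\beta}$. The scalars act on them with the same weight as on $U^*$, and the alternating sum of their ranks is $\dim U$. Since $s_i\lambda\cdot s_i\beta=\lambda\cdot\beta$, the induction hypothesis gives (2).

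(3) We may omit zero terms from $\bv$. As $\beta$ is indivisible, there is $\theta$ with $\theta\cdot\beta=0<\theta\cdot v^1$. By \eqref{eq:est}, the cohomology modules of any $\Ind N$ are $\theta$-unstable. But $C_\beta$ is $\theta$-semistable, by (2) and Lemma~\ref{lem:ss}, and it is the only simple holonomic module. Thus $\Ind$ is zero, and so is its right adjoint.
\end{proof}

\subsection{Dimension vectors of positive norm}

\begin{Proposition}\label{prop:pos}
Suppose $(v,v)>0$. For $\theta\in v^\perp$ outside finitely many hyperplanes, there is at most one $\theta$-semistable simple holonomic $\lambda$-module in dimension $v$. There is none unless $v=n\beta$ with $\beta\in\Delta_\lambda^+$.
\end{Proposition}

\begin{proof}
We use induction on $|v|$. The case $v=n\alpha_i$ is clear. Otherwise choose $i$ with $(v,\alpha_i)>0$. We may assume $\theta_i\neq0$. We treat $\theta_i>0$; the other case is dual, with $i$ made a sink.

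Semistable points have no subrepresentation supported at $i$, so they lie over $\M_v^\circ$. A semistable simple module is therefore the intermediate extension of its restriction to $\M_v^\circ$. Transport the restriction to $\M^\circ_{s_iv}$ and take the intermediate extension there. This assignment is injective. It suffices to show that the result is $s_i\theta$-semistable.

Write the maps at $i$ in a preprojective module $M$ as $V_i\xrightarrow{a}\widetilde V\xrightarrow{b}V_i$. On cotangent spaces, the isomorphism $\M_v^\circ\cong\M_{s_iv}^\circ$ sends $M$ to the module $M'$ with maps $\widetilde V\xrightarrow{a'}V_i'\xrightarrow{b'}\widetilde V$. Here $a'$ is the cokernel of $a$ and $b'a'=\pm ab$. Suppose that $M$ is semistable. Choose a submodule $N\subset M'$ maximizing $s_i\theta\cdot\dim N$. Since $(s_i\theta)_i<0$, we have $N_i=a'(\widetilde N)$, where $\widetilde N=\bigoplus_{i\to j}N_j$. Replacing $N_i$ by $a^{-1}(\widetilde N)$ gives a submodule of $M$ of dimension $s_i\dim N$. Hence $s_i\theta\cdot\dim N\le0$, as required.
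\end{proof}

\section{The canonical base and a character formula}\label{sec:char}

\subsection{Products of the modules $C_\beta$}
For a word $\bb$, put $C_{\bb}=C_{\beta_1}\boxtimes\cdots\boxtimes C_{\beta_n}$ and $M_{\bb}=\Ind C_{\bb}$. The next computation follows Lusztig's computation for constant sheaves \cite[Chapter 13]{Lu2}.

\begin{Lemma}\label{lem:ext}
The pairing $\form{M_{\bb}}{M_{\bg}}$ is given by \eqref{eq:form}.
\end{Lemma}

\begin{proof}
Let $\mathcal Z=\mathcal F_{\bb}\times_{\M_v}\mathcal F_{\bg}$, and let $\mathbb D$ be the duality. By base change, $\Ext^*(M_{\bb},M_{\bg})$ is the cohomology of
\[
\mathsf r_1^!\mathbb DC_{\bb}\otimes^!\mathsf r_2^!C_{\bg}\,[-d(\bb)-d(\bg)]
\]
on $\mathcal Z$. Stratify $\mathcal Z$ by the relative position $u=(u_{ab})$ of the two flags, where $u_{ab}$ is the dimension vector of $\gr_a\gr_bV$. Take the $!$-restriction to each stratum.

A stratum maps to the fibre product of $\prod_a\mathcal F_{u_{a\bullet}}$ and $\prod_b\mathcal F_{u_{\bullet b}}$ over $\prod_{a,b}\M_{u_{ab}}$. This map is smooth, and its fibres are quotients of affine spaces by unipotent groups. Let $f_u$ be its relative dimension. Our complex is a $!$-pullback along this map. By the K\"unneth formula, the stratum contributes the cohomology of
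\[
\bigl(\boxtimes_a\,\mathsf r_*\mathsf p^!\,\mathbb DC_{\beta_a}\bigr)\otimes^!\bigl(\boxtimes_b\,\mathsf r_*\mathsf p^!\,C_{\gamma_b}\bigr)\,[2f_u-d(\bb)-d(\bg)]
\]
on $\prod\M_{u_{ab}}$. Apply Proposition~\ref{prop:C}(3) for $\lambda$ and for $-\lambda$. The contribution vanishes unless every row and every column of $u$ has just one nonzero entry. Then $u$ is given by a bijection $w$ as in \eqref{eq:form}, and
\[
f_u=-\sum_{a<b,\ w(a)<w(b)}\langle\beta_b,\beta_a\rangle,\qquad
2f_u-d(\bb)-d(\bg)=\sum_{a<b,\ w(a)>w(b)}(\beta_a,\beta_b).
\]
The contribution is $H^*(B\C^*)^{\otimes n}$ with this shift. All the shifts have the parity of $d(\bb)+d(\bg)$, so the spectral sequence of the stratification degenerates.
\end{proof}

\begin{Theorem}\label{thm:can}
The assignment $e_\beta\mapsto C_\beta$ defines an injective algebra homomorphism $\mathbf f\to\K\otimes\Q(q)$. It sends each $b\in\mathbf B_\lambda$ to the class of a simple admissible module $L_b$.
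\end{Theorem}

\begin{proof}
For nonzero $x\in\K\otimes\Q(q)$ we have $\form xx\neq0$, as one sees from the lowest power of $q$. By Lemma~\ref{lem:ext}, the kernel of the map from the free algebra is therefore exactly the radical of \eqref{eq:form}. This gives the injection. It preserves the forms and commutes with the bar involutions.

By Proposition~\ref{prop:C}(1), the image of $e_\beta^n$ is $c\,C_\beta^{(n)}$ for some $c\in\Z_{\ge0}[q^{\pm1}]$. Comparing norms gives $c=[n]!$. Hence the image of $b$ lies in $\K$; write it as $\sum c_LL$. Since $\form bb\in1+q\Z[[q]]$, we have $c_L\in\Z[q]$ and $\sum c_L(0)^2=1$. Bar invariance makes each $c_L$ constant. So $b\mapsto\pm L_b$, and the simple modules $L_b$ are pairwise distinct. Finally, $b$ occurs in some $e_{\bb}$. The coefficients of $b$ in $e_{\bb}$ and of $L_b$ in $M_{\bb}$ are both nonnegative, so the sign is $+$.
\end{proof}

\subsection{Characters}
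Let $\bb$ be a word with sum $v$, and let $U$ be a finite dimensional $G$-module. Let $z\in G$ act by the scalar $z_a$ on the block $V^a$ of dimension $\beta_a$. Put
\begin{equation}\label{eq:Phi}
\Phi_U(\bb)=\operatorname{Res}\ \tr(z,U)\prod_az_a^{\lambda\cdot\beta_a-\langle\beta_a,v\rangle}\prod_{a<b}(z_b-z_a)^{(\beta_a,\beta_b)} .
\end{equation}
Here each factor is expanded in increasing powers of $z_a/z_b$ for $a<b$, and $\operatorname{Res}$ is the coefficient of $(z_1\cdots z_n)^{-1}$.

Quantum factorials do not vanish at $q=-1$. So each $b\in\mathbf B_{\lambda,v}$ can be written as $\sum c_{\bb}(q)e_{\bb}$ with all $c_{\bb}$ regular at $q=-1$. Put $\Phi_U(b)=\sum c_{\bb}(-1)\Phi_U(\bb)$. The next theorem shows that this does not depend on the expression.

\begin{Theorem}\label{thm:char}
We have $\dim L_b[U]=\Phi_U(b)$.
\end{Theorem}

\begin{proof}
By Theorem~\ref{thm:can} it suffices to show
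\begin{equation}\label{eq:euler}
\sum_k(-1)^k\dim H^k(M_{\bb})[U]=\Phi_U(\bb).
\end{equation}
Factor $\mathsf p$ as $G\times_{G_{\ge0}}E_{\ge0}\hookrightarrow G/G_{\ge0}\times E\to E$. The first direct image is the homogeneous quasi-coherent sheaf on $G/G_{\geq0}$ whose fibre is the $G_0$-module
\[
N=C_{\bb}\otimes\Sym(E_{>0}^*)\otimes\Sym(E_{<0})\otimes\det E_{<0}.
\]
The second is computed by the de Rham complex of $G/G_{\ge0}$, shifted by $\dim\fu$. The cotangent space at the base point is $\fu$. For a $G_{\geq0}$-module $X$, the invariant part of the cohomology of the associated homogeneous sheaf is $H^*(\fu,X)^{G_0}$. So the left side of \eqref{eq:euler} is
\[
(-1)^{\dim\fu}\sum_{j,k}(-1)^{j+k}\dim\bigl(\Lambda^j\fu\otimes\Lambda^k\fu^*\otimes N\otimes U^*\bigr)^{G_0}.
\]
Each term is finite, because $C_{\bb}$ is admissible and has a single $\nu$-weight, while $E^*_{>0}$ and $E_{<0}$ have negative weights.

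By Proposition~\ref{prop:C}(2), $\dim(C_{\bb}\otimes X)^{G_0}$ is the constant term of $\prod_a z_a^{\lambda\cdot\beta_a}\tr(z^{-1},X)$. Fix $a<b$ and put $y=z_a/z_b$. The exterior algebras and the sign contribute $y^{-\beta_a\cdot\beta_b}(1-y)^{2\beta_a\cdot\beta_b}$. An arrow $i\to j$ contributes $(1-y)^{-\beta_{b,i}\beta_{a,j}}$ through $E_{>0}$ and $(y/(1-y))^{\beta_{a,i}\beta_{b,j}}$ through $E_{<0}$. The product for this pair is
\[
y^{-\langle\beta_a,\beta_b\rangle}(1-y)^{(\beta_a,\beta_b)}=z_a^{-\langle\beta_a,\beta_b\rangle}z_b^{-\langle\beta_b,\beta_a\rangle}(z_b-z_a)^{(\beta_a,\beta_b)} .
\]
Multiply over all pairs and use $\langle\beta_a,\beta_a\rangle=1$. This gives \eqref{eq:euler}.
\end{proof}

\section{Stability and completeness of the list}\label{sec:all}

\subsection{Opposite stabilities}

\begin{Proposition}\label{prop:opp}
Let $v\ne0$ and $(v,v)\le0$. Let $\theta\in\Z^I$ satisfy $\theta\cdot v=0$, and $\theta\cdot u\neq0$ for all $0<u<v$ not proportional to $v$. Then no simple admissible $\lambda$-module is both $\theta$-semistable and $(-\theta)$-semistable.
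\end{Proposition}

\begin{proof}
Let $P$ be simple, admissible and $\theta$-semistable. We prove two statements.
\begin{enumerate}
\item[(a)] For every $U$, the sequence $\dim P[U\chi^{-n}]$, $n\geq0$, is bounded.
\item[(b)] For some $U$, the sequence $\dim P[U\chi^{n}]$, $n\ge0$, is unbounded.
\end{enumerate}
Statement (a) for $\theta$ contradicts (b) for $-\theta$, so this suffices.

(a) Fix a $G$-stable good filtration $F$, with Rees module $\widetilde P\subset P[\hbar^{\pm1}]$. Call a graded module over the Rees algebra of $D$ \emph{negligible} if each finitely generated submodule has a finite filtration by $S$-modules supported outside $T^{ss}$. This class is closed under subquotients, extensions and sums. Let $\widetilde P'/\widetilde P$ be the largest negligible submodule of $P[\hbar^{\pm1}]/\widetilde P$. Then $\widetilde P'$ is the Rees module of a $G$-stable filtration $F'\supset F$, which need not be good.

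The kernel and cokernel of $\gr P\to\gr'P$ are subquotients of $\widetilde P'/\widetilde P$. So this map is an isomorphism over $T^{ss}$. Moreover $\gr'P$ embeds in $P[\hbar^{\pm1}]/\widetilde P'$, so it has no nonzero section supported outside $T^{ss}$. Therefore
\[
\gr'P\hookrightarrow\Gamma(T^{ss},\gr P).
\]
The intersection $\bigcap_kF'_k$ is a submodule of $P$. It is not $P$, since semistability gives $\gr'P\neq0$. Hence it is zero. As isotypic components are finite dimensional, $P\cong\gr'P$ as $G$-modules.

Choose $k>0$ so that $\chi^k$ descends to a relatively very ample bundle $\mathcal O(1)$ on $X=T^{ss}/\!/G$. We obtain
\[
P[U\chi^{-kn}]\hookrightarrow H^0(X,\mathcal G(-n)),
\]
where $\mathcal G$ is the coherent sheaf of $G$-invariants in the direct image of $\gr P\otimes U^*$. Its support is projective, because $\Ch P$ is nilpotent. Now $h^0(\mathcal G(-n))$ is bounded for $n\geq0$. Indeed, modulo its largest subsheaf of finite length, $\mathcal G$ admits a linear form that is not a zero divisor. Applying this to $U,U\chi^{-1},\dots,U\chi^{1-k}$ proves (a).

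(b) Let $Z$ be a component of $\Ch P$ meeting $T^{ss}$. We claim that its image in $X$ is not a point. Take $x\in Z\cap T^{ss}$ whose orbit is closed in $T^{ss}$. By \cite{Ki}, $x=\bigoplus_jB_j^{\oplus n_j}$ with distinct stable $B_j$, and its stabilizer is $H=\prod\GL_{n_j}$. Each $u_j=\dim B_j$ is proportional to $v$, so $(u_j,u_j)\le0$.

Work in an invariant affine neighbourhood $T_f\subset T^{ss}$ of $x$, and let $\mathcal I$ be the ideal of the orbit. Taking invariants in $\mathcal I\to\mathcal I/\mathcal I^2$ shows that the differentials at $x$ of invariant functions span the annihilator of $(\g x)^H$ in $(T^H)^*$. We have $T^H=\bigoplus T_{u_j}$ and $\dim(\g x)^H=\sum(\dim G_{u_j}-1)$. So the dimension of this annihilator exceeds $\frac12\dim T^H$ by
\[
\sum_j\bigl(1-\tfrac12(u_j,u_j)\bigr)>0 .
\]
It is therefore not isotropic. Thus there are invariant functions $g_1,g_2$ on $T_f$, vanishing at $x$, whose Poisson bracket does not vanish at $x$. If the image of $Z$ were a point, both would vanish on $Z\cap T_f$. This contradicts the involutivity of $Z$ \cite{Gab}, and proves the claim.

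It follows that $\dim\C[Z][\chi^n]$ is unbounded. Let $W\subset\gr P$ be a finite dimensional $G$-stable generating subspace. Then $S/\operatorname{Ann}(\gr P)$ embeds in $\Hom(W,\gr P)$ and maps onto $\C[Z]$. So $\dim P[W\chi^n]$ is unbounded.
\end{proof}

\subsection{Unstable modules}
Let $m_u^\theta$ be the number of $\theta$-semistable simple admissible $\lambda$-modules in dimension $u$.

\begin{Proposition}\label{prop:bound}
The number of $\theta$-unstable simple admissible $\lambda$-modules in dimension $v$ is at most $\sum_{\bv}\prod_jm^\theta_{v^j}$, where $\bv$ runs over the unstable types with sum $v$.
\end{Proposition}

\begin{proof}
Let $P$ be such a module. The Harder--Narasimhan polygon of a representation $M$ is the upper concave hull of the points $(|\dim M'|,\theta\cdot\dim M')$, $M'\subset M$. Choose a point of $\Ch P$ whose polygon is minimal for the pointwise order. Let $\bv$ be its Harder--Narasimhan type, with slopes $\sigma_1>\dots>\sigma_r$ and polygon $p$. Then $r\geq2$. After rescaling we may assume that $\theta$ and the $\sigma_j$ are integral.

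We use the notation of \S\ref{subsec:ind} and put
\[
\psi=\prod_{i,j}(\det V_i^j)^{\theta_i-\sigma_j}.
\]
This character of $G_0$ is trivial on $\nu$ and pairs negatively with every root of $\fu$. Say that an irreducible $G_0$-module $U$ \emph{occurs} in a $G_0$-module $X$ if $X[U\psi^n]\ne0$ for infinitely many $n>0$. Let $\deg X$ be the supremum of the $\nu$-weights of those $U$ that occur. It is $-\infty$ if there are none.

We shall attach to $P$ a simple admissible module $N$ for $G_0$ in which some $U$ occurs, and show that $(\bv,N)$ determines $P$. Its parameter will differ from $\lambda$ by a character depending only on $\bv$. By Lemmas~\ref{lem:basic}(3) and \ref{lem:ss} there are $\prod_jm^\theta_{v^j}$ such modules $N$, so the proposition will follow.

\smallskip
\emph{Step 1: $\deg P^{G_{<0}}$ is finite.}
The algebra $B=S^{G_{<0}}$ is finitely generated, and $X=(\gr P)^{G_{<0}}$ is a finitely generated $B$-module \cite{Gr}. Put $R=\bigoplus_{n\ge0}B[\psi^n]$, with irrelevant ideal $R_+$. Its elements are the invariant sections of powers of an ample bundle on $T\times G/G_{\le0}$. By the Hilbert--Mumford criterion, some element of $R_+$ is nonzero at a point $M\in T$ if and only if
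\begin{equation}\label{eq:HM}
\theta\cdot\dim M'\le\sum_j\sigma_j\,|\dim\gr^jM'|\qquad\text{for all subrepresentations }M'\subset M .
\end{equation}
Here $\gr^j$ refers to the opposite flag $\overline F^{\,j}=V^j\oplus\dots\oplus V^r$.

The associated graded of our chosen point lies in $\Ch P\cap T_0$. It is a direct sum of semistable modules of slopes $\sigma_j$, so it satisfies \eqref{eq:HM}. Thus some homogeneous $f\in R_+$ does not vanish on $\Ch P$. The localization $(\gr P)_f$ is nonzero, so it has a nonzero vector invariant under the unipotent group $G_{<0}$. Hence $X_f\neq0$, and some $U$ occurs in $X$.

Now let $M\in\Ch P$ satisfy \eqref{eq:HM}. The right side of \eqref{eq:HM} is at most $p(|\dim M'|)$. So the polygon of $M$ lies below $p$, and equals $p$ by minimality. Equality at the $j$-th corner forces the $j$-th Harder--Narasimhan submodule to be complementary to $\overline F^{\,j+1}$. Therefore $M\in G_{<0}\cdot T_{\ge0}$.

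Let $B_+\subset B$ be the ideal generated by the elements of positive $\nu$-weight. It vanishes on $G_{<0}\cdot T_{\geq0}$. So $R_+B_+$ vanishes on $\Ch P$, and $R_+^KB_+^KX=0$ for some $K$. By finite generation, all elements of $X$ of sufficiently large $\nu$-weight lie in $B_+^KX$. If $U$ has such a weight, the finitely generated $R$-module $\bigoplus_{n\geq0}X[U\psi^n]$ is killed by $R_+^K$. So $U$ does not occur. This completes Step 1.

\smallskip
\emph{Step 2: two kinds of cohomology.}
Put $d=\dim\fu$. We apply Kostant's theorem \cite{Ko}. Each irreducible $G_0$-module appears in $H^*(\fu,W)$ for at most one irreducible $G$-module $W$, and then only once. The degree in which it appears is the number of roots of $\fu$ pairing negatively with its $\rho$-shifted highest weight. Hence $H^*(\fu,P)$ has finite multiplicities. For fixed $U$ and large $n$, the type $U\psi^n$ appears only in
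\[
H^d(\fu,P)\cong P^{G_{<0}}\otimes\Lambda^d\fu^* .
\]
By Step 1, $\deg H^*(\fu,P)$ is finite. If $H^d(\fu,P)[U\psi^n]$ is nonzero, it equals $P[W]$ for an irreducible $W$ depending only on $U\psi^n$.

Let $\fk\subset D$ be spanned by the linear functions vanishing on $E_{\ge0}$ and the constant vector fields along $E_{>0}$. These are the linear generators of positive weight, and they commute. The Koszul complex of $\fk$ computes restriction to $E_{\ge0}$ followed by direct image to $E_0$, up to a shift and a character of $G_0$ depending only on $\bv$. So the $H^k(\fk,P)$ are holonomic modules on $E_0$, and they are $\lambda$-modules up to that character. Since $\nu$ acts trivially on $E_0$, they all have the same $\nu$-weight $c$.

\smallskip
\emph{Step 3: comparison.}
The Lie algebra $\fs=\fu\ltimes\fk$ acts on $P$, where $\fu$ acts through $G$. Let $\mathfrak a$ be $\fu$ or $\fk$, and consider the restriction of cochains $C^*(\fs,P)\to C^*(\mathfrak a,P)$. Refine the Hochschild--Serre filtration by the $\nu$-weights of $\Lambda^*(\fs/\mathfrak a)^*$. We find that the kernel has a finite $G_0$-stable filtration by shifts of complexes $C^*(\mathfrak a,P)\otimes Y$, where $Y$ is finite dimensional of negative $\nu$-weight.

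Taking $\mathfrak a=\fu$ shows that $H^*(\fs,P)$ has finite multiplicities. Taking $\mathfrak a=\fk$ shows that its part of weight $c$ is $H^*(\fk,P)$. So the $H^k(\fk,P)$ are admissible.

In both cases $\deg H^*(\mathfrak a,P)<+\infty$. If the weight of $U$ is at least this degree, $U$ occurs in none of the $H^*(\mathfrak a,P)\otimes Y$. Then restriction is an isomorphism on the $U\psi^n$-components of cohomology for large $n$. It follows that the degrees for $\fu$, $\fs$ and $\fk$ coincide. They are finite by Step 2, so they equal $c$. For $U$ of weight $c$ and large $n$ we obtain
\begin{equation}\label{eq:comp}
H^d(\fk,P)[U\psi^n]\xleftarrow{\ \sim\ }H^d(\fs,P)[U\psi^n]\xrightarrow{\ \sim\ }H^d(\fu,P)[U\psi^n].
\end{equation}
In particular, $H^d(\fk,P)$ has a composition factor $N$ in which some $U$ occurs.

\smallskip
\emph{Step 4: $N$ determines $P$.}
This is the argument of \cite[\S3]{Vo}. Put $\U_0=D(E_0)\rtimes U(\g_0)$, and let $\overline\fs$ be the analogue of $\fs$ with negative weights. Then $\U=U(\overline\fs)\otimes\U_0\otimes U(\fs)$. Each $a\in\U^G$ has weight zero, so $a\in\varpi(a)+\U\fs$ for a unique $\varpi(a)\in\U_0^{G_0}$.

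The algebra $\U$ is free over $U(\fs)$. Hence an injective resolution $P\to\mathcal J$ over $\U$ computes all three cohomologies, and the maps in \eqref{eq:comp} come from $\mathcal J^{\fk}\supset\mathcal J^{\fs}\subset\mathcal J^{\fu}$. The first inclusion is $\U_0$-linear. On $\mathcal J^\fs$ the element $a$ acts as $\varpi(a)$. So \eqref{eq:comp} is an isomorphism of $\U^G$-modules, where $\U^G$ acts on the left term through $\varpi$.

Choose a large $n$ with $N[U\psi^n]\ne0$. This space is then a subquotient of the $\U^G$-module $P[W]$, with $W$ as in Step 2. By Lemma~\ref{lem:basic}(1), it equals $P[W]$. If $P'$ gives the same pair $(\bv,N)$, we may use the same $U$ and $n$ for both modules. We get $P[W]\cong P'[W]$, and so $P\cong P'$.
\end{proof}

\subsection{Completeness}

\begin{Theorem}\label{thm:all}
Every simple admissible $\lambda$-module is isomorphic to $L_b$ for a unique $b\in\mathbf B_\lambda$.
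\end{Theorem}

\begin{proof}
By \eqref{eq:est}, the image of $J_v^\theta$ in $\K_v\otimes\Q(q)$ lies in the span of the $\theta$-unstable $L_b$. By Lemma~\ref{lem:pbw}, at least $a_v-a_v^\theta$ of the $a_v$ modules $L_b$ in dimension $v$ are therefore unstable.

We use induction on $|v|$, the case $v=0$ being trivial. For $0<u<v$, the induction hypothesis and the previous paragraph give $m_u^\theta\le a_u^\theta$. By Proposition~\ref{prop:bound} and Lemma~\ref{lem:pbw}, there are at most $a_v-a_v^\theta$ unstable simple admissible modules in dimension $v$. Hence, for every $\theta$, there are exactly that many, and they are all of the form $L_b$.

If $(v,v)\le0$, take $\theta$ as in Proposition~\ref{prop:opp}. Every simple admissible module is unstable for $\theta$ or for $-\theta$, and we are done.

If $(v,v)>0$, take $\theta$ as in Proposition~\ref{prop:pos}. Then $m_v^\theta\le1$. If $m_v^\theta=1$, then $v=n\beta$ with $\beta\in\Delta_\lambda^+$. In that case $\mathfrak n_\lambda$ has a nonzero element of degree $\beta$, so $a_v^\theta\geq1$. Thus $m_v^\theta\le a_v^\theta$ in either case. There are then at most $a_v$ simple admissible modules in all, and the $L_b$ exhaust them.
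\end{proof}

\section{Finite dimensional simple modules}\label{sec:fd}

\subsection{The dimension formula}
Let $\Phi$ be the functional $\Phi_U$ of \eqref{eq:Phi} for the trivial module $U$.

\begin{Theorem}\label{thm:main}
Let $\mathcal Q$ be a quiver without loops, and let $v$ and $\lambda\in\C^I$ be arbitrary. The modules $L_b^G$, for $b\in\mathbf B_{\lambda,v}$ with $\Phi(b)\neq0$, form a complete list without repetitions of the finite dimensional simple $\A_\lambda(v)$-modules. Moreover
\[
\dim L_b^G=\Phi(b).
\]
\end{Theorem}

\begin{proof}
Combine Lemma~\ref{lem:basic}(2) with Theorems~\ref{thm:all} and \ref{thm:char}.
\end{proof}

For a framed quiver with framing $w$, add a vertex $\infty$ of dimension $1$ with $w_i$ arrows $i\to\infty$, and put $\lambda_\infty=-\lambda\cdot v$. The larger group is the product of $G$ and the scalars. The scalars act trivially on $E$, and the extended parameter vanishes on them. So the reduction is unchanged, and the theorem applies to all framed quivers without loops.

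\subsection{Transfer to integral parameters}
Let $\mathcal Q_\lambda$ be a quiver with vertex set $\Pi_\lambda$ and $-(\beta,\gamma)$ edges between distinct $\beta$ and $\gamma$, oriented in any way. Let $\langle\ ,\ \rangle'$ be its Euler form. For a dimension vector $\mathbf n=(n_\beta)$ with $\sum n_\beta\beta=v$, define an integral parameter on the support of $\mathbf n$ by
\[
\lambda^{\mathbf n}_\beta=\lambda\cdot\beta-\langle\beta,v\rangle+\langle\beta,\mathbf n\rangle' .
\]

\begin{Corollary}\label{cor:transfer}
There is a dimension preserving bijection between the finite dimensional simple $\A_\lambda(v)$-modules and the disjoint union, over all such $\mathbf n$, of the finite dimensional simple modules of the algebras $\A_{\lambda^{\mathbf n}}(\mathbf n)$ for $\mathcal Q_\lambda$.
\end{Corollary}

\begin{proof}
The set $\mathbf B_{\lambda,v}$ is the disjoint union of the degree $\mathbf n$ parts of the canonical base for $\mathcal Q_\lambda$. The exponents in \eqref{eq:Phi} are the same for the two quivers, by the choice of $\lambda^{\mathbf n}$. Apply Theorem~\ref{thm:main} to both.
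\end{proof}

\begin{Example}
Take an affine quiver with extending vertex $0$ and minimal imaginary root $\delta$. Add an arrow $0\to\infty$, and let $v=n\delta+\alpha_\infty$ with $n\geq2$ not a square. This gives the spherical symplectic reflection algebra for $\mathfrak S_n\ltimes\Gamma^n$.

Fix a positive root $\alpha$ of the finite system, and an integer $m>0$ prime to $n$. Let $\lambda$ be very general subject to $\lambda\cdot\alpha\in\Z$ and $\lambda\cdot\delta=m/n$, so that $\lambda_\infty=-m$. The only positive integral real roots below $v$ are $\alpha$, $\beta=n\delta-\alpha$ and $\alpha_\infty$. Their pairings are
\[
(\alpha,\beta)=-2,\qquad(\beta,\alpha_\infty)=-n,\qquad(\alpha,\alpha_\infty)=0 .
\]
So $\mathbf B_{\lambda,v}$ consists of the four distinct products of $e_\alpha$, $e_\beta$, $e_{\alpha_\infty}$.

Put $k=\lambda\cdot\alpha-n\langle\alpha,\delta\rangle$. The exponents of $z_\alpha$ and $z_{\alpha_\infty}$ in \eqref{eq:Phi} are $k$ and $-m-1$. The residue is nonzero only if $e_{\alpha_\infty}$ precedes $e_\beta$, and $e_\alpha$ precedes $e_\beta$ for $k<0$ or follows it for $k>0$. Thus there is no finite dimensional simple module if $k=0$. Otherwise there is exactly one, and its dimension is
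\[
|k|\binom{m+n-1}{n-1}.
\]
This holds for every nontrivial $\Gamma$, including those of types $D$ and $E$.
\end{Example}

\end{document}
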